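# Ground state energy of the dilute spin-polarized Fermi gas: Optimal bounds for general repulsive interactions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the interaction energy per particle of the three-dimensional spin-polarized Fermi gas equals the two-body Bethe–Goldstone energy up to an error $Ck_F^2(ak_F)^8$, where $a$ is the $p$-wave scattering length. The constant is the same for all repulsive radial interactions, and the exponent $8$ is optimal. A version of the bound holds for every such interaction that is integrable at infinity, including hard cores and the case $a=\infty$. As an application we determine the energy for power-law and van der Waals tails.

## 1. Introduction and Main Results

The energy of a dilute Fermi gas is expected to be governed by two-body scattering. For fermions with spin this was proved at leading order in [LSS05, FGHP21], and at the Huang–Yang order in [GHNS24, GHNS25]. For spin-polarized fermions the Pauli principle removes the $s$-wave. The interaction energy is then much smaller, and much more sensitive to the tail of the potential.

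Consider $N$ such fermions in the periodic box $\Lambda=[-L/2,L/2]^3$, with Hamiltonian
$$H_N=\sum_j-\Delta_{x_j}+\sum_{i<j}\sum_{n\in\mathbb Z^3}V(x_i-x_j+nL)\tag{1.1}$$
on $\bigwedge^NL^2(\Lambda)$. Let $E_N$ be its ground state energy, $\rho$ the density and $k_F=(6\pi^2\rho)^{1/3}$. For radial, compactly supported $0\le V\in L^1$, Lauritsen and Seiringer [LS24b] proved
$$\frac{E_N}N\ge k_F^2\Big[\frac35+\frac2{5\pi}(ak_F)^3-C_V(ak_F)^{3+3/10}|\log ak_F|+O(N^{-1/3})\Big].\tag{1.2}$$
The constant depends on $\|V\|_{L^1}$ and on the range of $V$. For hard cores, or for infinite range with $a<\infty$, they obtain an error $o((ak_F)^3)$. Their upper bound [LS24a] also captures a negative term of order $(ak_F)^5$, and further terms are predicted in [DZ19].

Here we remove the assumptions of local integrability and finite range. We prove matching upper and lower bounds with an optimal error and a constant independent of $V$.

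### 1.1. Precise statement of results

Let $V:\mathbb R^3\to[0,\infty]$ be measurable, radial and integrable outside some ball. We measure its size by any length $\ell>0$ with
$$\int_{|x|>\ell}V(x)\min\{|x|^2,k_F^{-2}\}\,dx\le\ell^3.\tag{1.3}$$
For fixed $V$ one can choose $\ell$ so that $\ell k_F\to0$ as $\rho\to0$. We write $\varepsilon(\rho)$ for any limit point of $E_N/N$ as $L\to\infty$ and $N/L^3\to\rho$. We do not track finite-size errors.

**Definition 1.1.** For $|k_1|,|k_2|\le k_F$ put $P=k_1+k_2$, $q=(k_1-k_2)/2$ and
$$g(k_1,k_2)=\inf_\chi\int_{\mathbb R^3}\Big(2|\nabla\chi|^2-2|q|^2|\chi|^2+V|\sin(q\cdot x)-\chi|^2\Big)dx.\tag{1.4}$$
The infimum is over odd $\chi\in H^1$ with $\hat\chi(p)=0$ unless $|P/2+p|>k_F$ and $|P/2-p|>k_F$. The *Bethe–Goldstone energy density* [BG57] is $e_{\rm BG}=(2\pi)^{-6}\iint g\,dk_1dk_2$.

**Theorem 1.2.** *There are universal constants $c,C>0$ such that (1.3) and $\ell k_F\le c$ imply*
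$$\Big|\varepsilon(\rho)-\frac35k_F^2-\frac{e_{\rm BG}}\rho\Big|\le Ck_F^2(\ell k_F)^8 .$$

**Proposition 1.3 (Optimality).** *There is $c'>0$ such that, for every sufficiently small $\ell k_F$, some $V$ satisfying (1.3) has a limit point $\varepsilon(\rho)\le\frac35k_F^2+e_{\rm BG}/\rho-c'k_F^2(\ell k_F)^8$.*

To compare with (1.2) we need the scattering function.

**Definition 1.4.** For bounded, compactly supported $V$, let $0\le\varphi_0\le1$ be the radial solution of $\varphi_0''+\frac4r\varphi_0'=-\frac12\nu$ vanishing at infinity, where $\nu=V(1-\varphi_0)$. Thus
$$\varphi_0(r)=\frac16\int_0^\infty\frac{\nu(t)\,t^4}{\max\{r,t\}^3}\,dt.\tag{1.5}$$
For general $V$, put $V_j=\min\{V,j\}1_{|x|\le j}$. The corresponding functions $\varphi_0$ increase with $j$, and we define $\varphi_0$ and the measure $\nu$ as the limits. The *$p$-wave scattering length* $a\in[0,\infty]$ is given by $24\pi a^3=\int|x|^2d\nu$.

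**Remark 1.5.** If $a<\infty$, then $\varphi_0\le a^3/r^3$ gives $\int_{|x|>5a}V|x|^2\le\frac{125}{124}24\pi a^3$. So (1.3) holds with $\ell=5a$, and the error in Theorem 1.2 is at most $Ck_F^2(ak_F)^8$. The potentials used for Proposition 1.3 have $a\le C\ell$, so this form is optimal too.

**Corollary 1.6.** *Let $\mathfrak j(t)=3(\sin t-t\cos t)/t^3$. Under the assumptions of Theorem 1.2,*
$$\varepsilon(\rho)=\frac35k_F^2+\frac\rho2\int\big(1-\mathfrak j(k_F|x|)^2\big)d\nu+O\big(k_F^2(\ell k_F)^5\big).\tag{1.6}$$
*If $V$ has range $R$ and $5ak_F\le c$, then*
$$\varepsilon(\rho)=k_F^2\Big[\frac35+\frac2{5\pi}(ak_F)^3+O(a^3R^2k_F^5)\Big].$$
*The constants are universal.*

By [LS24a, Theorem 1.3], the power $k_F^5$ cannot be improved.

**Corollary 1.7.** *Suppose $V(x)=\lambda|x|^{-s}$ for large $|x|$, with $\lambda>0$. As $k_F\to0$,*
$$\varepsilon(\rho)-\frac35k_F^2=\begin{cases}c_s\lambda k_F^s\,(1+o(1)),&3<s<5,\\[2pt] \frac{\lambda}{15\pi}k_F^5|\log k_F|\,(1+o(1)),&s=5,\\[2pt] \frac2{5\pi}a^3k_F^5+c_s\lambda k_F^s+O(k_F^7),&5<s<7,\end{cases}$$
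*where*
$$c_s=-\frac{3\,\Gamma(s+1)\,\Gamma(\frac{3-s}2)}{2^{s+2}\,\Gamma(1+\frac s2)^2\,\Gamma(\frac{5+s}2)}.$$
*For a repulsive van der Waals tail, $c_6=-2/189$.*

### 1.2. Second quantization

From now on $k_F=1$ and $\ell$ is small. Constants in $\lesssim$ are universal.

Let $B_F$ be the set of $k\in\Lambda^*=\frac{2\pi}L\mathbb Z^3$ with $|k|\le1$, and $N_F=\#B_F$. Let $\psi_F$ be the filled Fermi sea and $E_F$ its kinetic energy. Put $v=1_{B_F}$, $u=1-v$, $e(k)=||k|^2-1|$ and $\langle k\rangle=(1+|k|^2)^{1/2}$.

For $f$ on $\Lambda^*$, the norms $\|f\|_r$ refer to the measure $L^{-3}\sum_k$, and $\check f(x)=L^{-3}\sum f(k)e^{ikx}$. The operators
$$a[f]_x=L^{-3/2}\sum_kf(k)e^{ikx}a_k,\qquad a^*[f]_x=(a[\bar f]_x)^*$$
have norm $\|f\|_2$. We split $a_x=b_x+c_x$, with $b_x=a[u]_x$ and $c_x=a[v]_x$. Let $d_k=a_k$ for $k\notin B_F$ and $d_k=a_k^*$ for $k\in B_F$. On $N$-particle states the kinetic energy is
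$$\mathbb K=E_F+(N-N_F)+\sum_ke(k)d_k^*d_k.\tag{1.7}$$

For a pair of particles, $k_1,k_2$ are the incoming momenta and $p_{1,2}=P/2\pm p$ the outgoing ones. We abbreviate $vv=v(k_1)v(k_2)$, $uu=u(p_1)u(p_2)$ and $Q=uu\,vv$.

A family $A_{k_1k_2}$ of odd functions or distributions, antisymmetric in $k_1,k_2$, defines the two-body operator $e^{ik_1x+ik_2y}\mapsto e^{iP(x+y)/2}A_{k_1k_2}(x-y)$. Its *symbol* is $A(p_1,p_2;k_1,k_2)=\hat A_{k_1k_2}(p)$. We use one letter for the family, the operator and the symbol, and set
$$d\Gamma(A)=\frac1{2L^3}\sum_{p_1+p_2=k_1+k_2}A(p_1,p_2;k_1,k_2)\,a_{p_1}^*a_{p_2}^*a_{k_2}a_{k_1}.$$
Families are indexed by $|k_1|,|k_2|\le2$. The family $\phi=i\sin(q\cdot x)$ is the projection onto such pairs.

Expectations are taken **per unit volume**: $\langle O\rangle_\xi=L^{-3}\langle\xi,O\xi\rangle$, and $\langle O\rangle_F=\langle O\rangle_{\psi_F}$. For example,
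$$\langle d\Gamma(A^*A')\rangle_F=L^{-6}\sum_{k_1,k_2\in B_F}\langle A_{k_1k_2},A'_{k_1k_2}\rangle.$$

### 1.3. Heuristics

The effective interaction has strength $\ell^3$, and a fraction $\ell^5$ of the particles is excited out of the Fermi sea. The two-body approximation should therefore fail at order $\ell^8$. This is also the order of the three-body term found in [WT21].

For the lower bound we complete two squares, following [GHNS25]. As there, we include the scattering of particles just outside the Fermi sea, so that the self-energies of particles and holes cancel. The heat-kernel representation of energy denominators comes from [GHNS24]. We solve the two-body problem by the reference spectrum method of [BBP63].

For the upper bound we start from a unitary trial state as in [FGHP21, LS24b]. We then delete the rare particles with two close neighbours and apply a two-body unitary to every remaining close pair. This avoids both a cluster expansion and a localization into small boxes. Removing a core by a unitary is an idea from nuclear physics [FNRS98]; our unitary is built from the folding operator of [CM91].

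## 2. Reduction to Finite-Volume Bounds

In the next two propositions and in Sections 3–6, $V$ is bounded, satisfies (1.3) and is supported in $|x|\le R$, with $R\ge1$. We assume $L\ge L_0(\ell,R)$. **Nothing depends on $\|V\|_\infty$.** Put $e_*=\frac35\rho+e_{\rm BG}$.

**Proposition 2.1.** *For all $M\le2N_F$ we have $E_M\ge L^3(e_*-C\ell^8)-C|M-N_F|$.*

**Proposition 2.2.** *Let $V_\infty\ge0$ be radial and supported in $|x|\ge R$, with $\int V_\infty\le\ell^9$. There are probabilities $\pi_M$, $M\le N_F$, such that the energies for the interaction $V+V_\infty$ satisfy*
$$\sum\pi_ME_M\le L^3(e_*+C\ell^8),\qquad\sum\pi_M(N_F-M)\le C\ell^{10}L^3 .$$

*Proof of Theorem 1.2.* For $|k_1|,|k_2|<1$, the kinetic part of (1.4) is equivalent to $\|\chi\|_{H^1}^2$ on the constrained space. Weak compactness and Fatou's lemma then give $e_{\rm BG}[V_j]\uparrow e_{\rm BG}[V]$. Since $V\ge V_j$, Proposition 2.1 implies the lower bound.

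For the upper bound, choose $R$ so that $V_\infty=V1_{|x|>R}$ is as in Proposition 2.2. Suppose first that $V$ is bounded on $|x|\le R$. Let primes refer to the Fermi momentum $1+\ell^8$, for which (1.3) still holds.

The difference of the two sides in the primed Proposition 2.1 is nonnegative and has $\pi'$-mean $O(\ell^8L^3)$. Since $N_F'-N\gtrsim\ell^8L^3$, the event $M<N$ has $\pi'$-probability $O(\ell^2)$. Hence some $M\ge N$ satisfies $E_M\le L^3(e_*'+C\ell^8)$, and $E_N\le E_M$ because $V\ge0$. Averaging the primed Proposition 2.1 against the unprimed $\pi$ gives $e_*'\le e_*+C\ell^8$.

Finally, remove the boundedness assumption by monotone convergence of quadratic forms at fixed $L$. Here we use that $L_0$ is uniform and that $e_{\rm BG}$ increases with $V$. ∎

**Structure of the paper.** Section 3 treats the two-body problem and Section 4 the operator bounds. Propositions 2.1 and 2.2 are proved in Sections 5 and 6. Section 7 proves the corollaries and Proposition 1.3.

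## 3. The Two-Body Problem

### 3.1. Norms

For radial $F\ge0$ and $\lambda>0$, integration along rays gives
$$\int F|h|^2\le2\int F_\lambda\,(|h|^2+\lambda^2|\nabla h|^2),\qquad F_\lambda(x)=\frac1\lambda\int_{(|x|-\lambda)_+}^{|x|}F(s)\,ds,\tag{3.1}$$
$$\int_{S^2}|h(r\hat x)|^2d\hat x\le r^{-1}\|\nabla h\|_2^2.\tag{3.2}$$
Put $V_>=V1_{|x|>\ell}$ and
$$[h]^2=\int_{|x|<4\ell}(|\nabla h|^2+\ell^{-2}|h|^2)+\int V_>|h|^2.$$
By (1.3), (3.2) and Hardy's inequality, for fixed $\zeta\in C_c^\infty$,
$$[h]\lesssim\|h\|_{H^1},\qquad[x_j\zeta h]\lesssim\ell\|h\|_{H^1},\qquad[h]\lesssim\ell^{3/2}\|h\|_{C^1}\ \text{ for odd }h.\tag{3.3}$$
Let $\theta$ be a radial cutoff equal to $1$ for $|x|\le5\ell/2$ and supported in $|x|<3\ell$.

Take a smooth partition of unity $\zeta_z=\zeta_0(\cdot-z)$, $z\in\mathbb Z^3$, with $\zeta_0$ even and $\zeta_z$ supported in $C_z=z+[-\frac34,\frac34]^3$. Only $|z|\le R+2$ will be considered. By (3.1) with $\lambda=1$, there are numbers $m_z$ with
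$$\int_{C_z}V|h|^2\le m_z\|h\|_{H^1}^2\quad(z\ne0),\qquad\sum_{z\ne0}m_z\lesssim\ell^3.\tag{3.4}$$

For a distribution $\mu$ define
$$\|\mu\|_{\mathcal Y}=\inf\sum_j\big(\|\langle p\rangle^{-1}\hat\mu_j\|_\infty+\ell^{3/2}\|\mu_j\|_{H^{-1}}\big),\qquad\|\mu\|_{\mathcal Y_1}=\inf\sum_j\|\mu_j\|_{H^{-1}}.$$
The infima are over decompositions $\mu=\sum\mu_j$ with each piece supported in one cube. Then $\ell^{3/2}\|\mu\|_{\mathcal Y_1}\le\|\mu\|_{\mathcal Y}\lesssim\|\mu\|_{\mathcal Y_1}$. Splitting at $|p|=1/\ell$ gives
$$\|\langle p\rangle^{-2}\hat\mu\|_2\lesssim\ell^{-1/2}\|\mu\|_{\mathcal Y},\qquad\|\langle p\rangle^{-3}\hat\mu\|_1\lesssim\ell^{-1}\|\mu\|_{\mathcal Y}.\tag{3.5}$$

A *core distribution* is an odd $\mu$ supported in $C_0$ with $|\langle h,\mu\rangle|\lesssim\ell^{3/2}[h]$. By (3.3) it satisfies
$$\|\mu\|_{\mathcal Y}\lesssim\ell^3,\qquad\|x_j\mu\|_{H^{-1}}\lesssim\ell^{5/2}.\tag{3.6}$$

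For a family $F$ with values in a normed space $\mathcal B$, let $\|F\|_{\mathcal A(\mathcal B)}$ be the infimum of $\sum\|y_\alpha\|_{\mathcal B}$ over all representations
$$F=\sum_\alpha f_\alpha(k_1)f'_\alpha(k_2)\,y_\alpha,\qquad|f_\alpha|,|f_\alpha'|\le1.$$
This norm is submultiplicative. By Fourier series, it is bounded by the $C^7$ norm in $(k_1,k_2)$ of a smooth extension of $F$.

Finally put $\|h\|_{(z)}=\|\zeta_zh\|_{H^1}$ for $z\ne0$, and $\|h\|_{(0)}=\|\zeta_0h\|_{H^1}+\ell^{-3/2}[\zeta_0h]$. For odd families set
$$\|h\|_{\mathcal X}=\sup_z\|h\|_{\mathcal A(\|\cdot\|_{(z)})}.$$
By (3.3), this is bounded by a constant times either $\sup_z\|\zeta_zh\|_{\mathcal A(C^1)}$ or $\ell^{-3/2}\|h\|_{\mathcal A(H^1)}$. In particular $\|\phi\|_{\mathcal X}\lesssim1$, since the phases $e^{\pm iq\cdot z}$ factorize.

### 3.2. Product symbols

We represent symbols as superpositions
$$A=\int f^1(p_1)f^2(p_2)f^3(k_1)f^4(k_2)\,d\lambda,\qquad|f^j|\le1,$$
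where the four *legs* $f^j$ depend on the integration variable.

- A product is *low* if all legs are supported in $|\cdot|\le12$.
- It is *high* if $f^1=1$, $\|f^2\|_2\le\ell^{-3/2}$, and $f^3,f^4$ are supported in $|\cdot|\le2$.

Let $\|A\|_{\rm lo}$ and $\|A\|_{\rm hi}$ be the least total variation of $\lambda$ in a representation by products of the respective kind. A high product restricted to $|p_1|\le8$ or to $|p_2|\le8$ is low.

**Lemma 3.1.**

(a) *Let $m(p,k_1,k_2)$ and all its derivatives be $O(\langle p\rangle^{-1})$. Then $\|m\hat\mu\|_{\rm hi}\lesssim\|\mu\|_{\mathcal A(\mathcal Y)}$. There is also a representation of $m\hat\mu$ with $f^1=1$ and $\int\|f^2\|_2\,d|\lambda|\lesssim\|\mu\|_{\mathcal A(\mathcal Y_1)}$.*

(b) *An odd family represented by low products has $\|A\|_{\mathcal X}\lesssim\int\|f^1\|_2\|f^2\|_2\,d|\lambda|$.*

(c) *For two products, $\|A'^*A\|_{\rm lo}\le\|f^1f'^1\|_2\|f^2f'^2\|_2$. If $f^1=f'^1=1$, then $\|A'^*A\|_{\rm lo}\le\|f^2f'^2\|_1$.*

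*Proof.* (a) It suffices to treat one piece $\mu$ that is independent of $k_1,k_2$. A translation produces a factorizing phase, so we may assume that $\mu$ is supported in $C_0$. Multiplication by $x^\alpha e^{-iPx/2}$ is bounded in the norms of such a piece, and its $H^{-1}$ norms on $\Lambda$ and on $\mathbb R^3$ are comparable. Hence $m\hat\mu$, evaluated at $p=P/2-p_2$, depends smoothly on $(k_1,k_2)$ in the norms $\|\cdot\|_\infty$ and $\|\cdot\|_2$ of the variable $p_2$. Expand it in a Fourier series.

For (b) and (c), note that
$$L^{-3}\sum_{p_1+p_2=P}h_1(p_1)h_2(p_2)=\int_\Lambda e^{-iPx}\,\check h_1\check h_2\,dx.$$
This is a superposition of factorizing phases with total mass at most $\|h_1\|_2\|h_2\|_2$. If $h_1=1$, it is a constant bounded by $\|h_2\|_1$. This proves (c).

For (b), use also that $e^{ipx}\zeta_z(x)$, for bounded $p$, is a superposition of phases $e^{ip\cdot s}$ with $C^1$-valued coefficients of bounded total mass. ∎

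**Definition 3.2.** A symbol $\chi=\chi^{\rm hi}+\chi^{\rm lo}$ is *admissible* if the following hold.

- Both parts vanish unless $p_1,p_2\notin B_F$, and $\chi^{\rm lo}=Q\chi^{\rm lo}$.
- $\|\langle p_2\rangle\chi^{\rm hi}\|_{\rm hi}\lesssim\ell^3$.
- $\chi^{\rm lo}$ is a superposition of low products such that $\sigma=\max_j\|f^j\|_2$ satisfies $\int\sigma\,d|\lambda|\lesssim\ell^2$ and $\int\sigma^2d|\lambda|\lesssim\ell^{5/2}$.

The weights $\langle p_1\rangle$, $\langle p_2\rangle$ and $\langle p\rangle$ are interchangeable, since their ratios are smooth multipliers. We take $f^2$ to vanish on $B_F$, and insert a factor $u$ into $f^1$ when needed.

In $\chi^{\rm hi}$ itself we have $\|f^2\|_2\lesssim\ell^{-1/2}$, as in (3.5). Thus both $\chi$ and $\ell p_1\chi$ have representations with
$$\int\|f^i\|_2\,d|\lambda|\lesssim\ell^2,\qquad\int\|f^i\|_2\|f^j\|_2\,d|\lambda|\lesssim\ell^{5/2}\qquad(i\ne j\text{ in }\{2,3,4\}).\tag{3.7}$$

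Put $J=\chi^*(e(p_1)+e(p_2))\chi=2\chi^*e(p_2)\chi$. If $\|\mu\|_{\mathcal A(\mathcal Y)}\lesssim\ell^3$, Lemma 3.1(c) yields
$$\begin{gathered}\|J\|_{\rm lo}+\|\chi^*\mu\|_{\rm lo}\lesssim\ell^3,\qquad\|\chi^*A\|_{\rm lo}\lesssim\ell^{5/2}\|A\|_{\rm lo},\\ \|(\chi^{\rm hi})^*\chi\|_{\rm lo}\lesssim\ell^5,\qquad\|\chi'^*\chi\|_{\rm lo}\lesssim\ell^4\quad(\chi'\text{ admissible}).\end{gathered}\tag{3.8}$$

### 3.3. The reference problem

On $\mathbb R^3$ let $K_0=(1-2\Delta)^{-1}$ and $G_0=V-V(K_0^{-1}+V)^{-1}V$. Then $G_0=V(1-K_0G_0)=(1-G_0K_0)V$, and
$$\langle h,G_0h\rangle=\min_\chi\Big\{\langle\chi,K_0^{-1}\chi\rangle+\int V|h-\chi|^2\Big\}.$$
The choice $\chi=\theta h$ and the Cauchy–Schwarz inequality give
$$|\langle h',G_0h\rangle|\lesssim[h'][h].\tag{3.9}$$

**Lemma 3.3.** *For $z\ne0$ we have $\|G_0\zeta_zh\|_{\mathcal Y_1}\lesssim m_z\|h\|_{(z)}$. Moreover $\|(1-\zeta_0)G_0\zeta_0h\|_{\mathcal Y_1}\lesssim\ell^3\|\zeta_0h\|_{H^1}$. If $h$ is odd and $\|h\|_{(0)}\lesssim1$, then $\zeta_0G_0\zeta_0h$ is a core distribution. Consequently*
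$$\|G_0h\|_{\mathcal A(\mathcal Y)}\lesssim\ell^3\|h\|_{\mathcal X}.$$

*Proof.* By (3.9), $G_0:H^1\to H^{-1}$ is bounded. For $z\ne0$, the identity $G_0=(1-G_0K_0)V$ and (3.4) give $\|G_0\zeta_zh\|_{H^{-1}}\lesssim m_z\|h\|_{(z)}$. For any $z$ and any $z'\ne0$, write
$$\zeta_{z'}G_0\zeta_zh=\zeta_{z'}V\zeta_zh-\zeta_{z'}VK_0G_0\zeta_zh.$$
The first term vanishes for all but 27 values of $z'$ and is controlled by (3.4). The second has $H^{-1}$ norm $\lesssim m_{z'}\|G_0\zeta_zh\|_{H^{-1}}$. Summing over $z'$ proves the first two claims. The third follows from (3.9). ∎

### 3.4. The Bethe–Goldstone equation

Let $0\le\eta(p)\le1$ be smooth and radial, with $\eta=0$ for $|p|\le5$ and $\eta=1$ for $|p|\ge6$. Define
$$e_{12}=(e(k_1)+e(k_2))\,vv,\qquad\mathcal E=e(p_1)+e(p_2)+e_{12},$$
$$K=\frac\eta{\mathcal E}+(1-\eta)\,Q\int_0^{\ell^{-2}}e^{-t\mathcal E}dt.$$
Where $Q=1$ we have $\mathcal E=2|p|^2-2|q|^2$. We let $K$ act by $K\mu(x)=L^{-3}\sum_{p\in P/2+\Lambda^*}K(p)\hat\mu(p)e^{ipx}$, and put $K_1=K-K_0$.

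**Lemma 3.4.** *There is an odd family $G$ with $G=V\psi$, where $\psi=\phi-\chi$ and $\chi=KG$. It satisfies*
$$\|G\|_{\mathcal A(\mathcal Y)}\lesssim\ell^3,\qquad\|K_1G\|_{\mathcal X}\lesssim\ell^2,\qquad\|G-G_0\phi\|_{\mathcal A(\mathcal Y)}\lesssim\ell^5.\tag{3.10}$$
*The symbol $\chi$ is admissible, with $\int\sigma^3d|\lambda|\lesssim\ell^3$.*

*Proof.* We first show $\|K_1\mu\|_{\mathcal X}\lesssim\ell^{-1}\|\mu\|_{\mathcal A(\mathcal Y)}$.

In each of the cases $vv=0$ and $vv=1$, the function $\eta/\mathcal E-K_0$ is smooth in $(k_1,k_2)$, with all derivatives $O(\langle p\rangle^{-4})$. On $\mathbb R^3$ its contribution is therefore bounded by (3.5). By Poisson summation, passing to the torus adds images that are $O(L^{-\infty})$ in $C^1$ on the cubes considered. They are negligible in $\mathcal A(C^1)$ too, as there are only $O(L^6)$ pairs $(k_1,k_2)$.

Next, $\|(1-\eta)\hat\mu\|_{\rm lo}\lesssim\|\mu\|_{\mathcal A(\mathcal Y)}$ by Lemma 3.1(a). Multiplication by the product $Qe^{-t\mathcal E}$ makes $\sigma\lesssim(1+t)^{-1/2}$. By Lemma 3.1(b), this part of $K$ has norm $O(|\log\ell|)$.

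By Lemma 3.3, $G_0K_1$ therefore has norm $O(\ell^2)$ on odd families in $\mathcal A(\mathcal Y)$. A Neumann series solves $G=G_0(\phi-K_1G)$ and gives (3.10). The identity $G_0=V(1-K_0G_0)$ turns this equation into $G=V(\phi-KG)$.

Take $\chi^{\rm hi}=\eta\hat G/\mathcal E$. Admissibility and the last claim follow from Lemma 3.1(a) and the bound on $\sigma$. ∎

As symbols,
$$G=\mathcal E\chi+G',\qquad G'=(1-\eta)\big(1-Q+Qe^{-\mathcal E/\ell^2}\big)G,\qquad\|G'\|_{\rm lo}\lesssim\ell^3.\tag{3.11}$$
For each $k_1,k_2$ we have $\langle\chi,G'\rangle\ge0$ and
$$\langle\chi,\mathcal E\chi\rangle+\langle\psi,V\psi\rangle=\langle\phi,G\rangle-\langle\chi,G'\rangle.\tag{3.12}$$

**Lemma 3.5.** $|\langle d\Gamma(G)\rangle_F-e_{\rm BG}|\le\ell^8$.

*Proof.* For fixed $k_1,k_2$ the same construction works on $\mathbb R^3$. As $L\to\infty$, the operators $K_1:\mathcal Y\to C^1$ converge in norm to their $\mathbb R^3$ versions, by Riemann sums. The convergence is uniform for $k_1,k_2$ in the Fermi ball, and the limits are continuous there. These operators do not involve $V$. Hence $\langle d\Gamma(G)\rangle_F\to(2\pi)^{-6}\iint\langle\phi,G\rangle$, uniformly in $V$.

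On $\mathbb R^3$, (3.12) gives $g\le\langle\phi,G\rangle$. Conversely, for any competitor $\chi_1$,
$$\int V|\phi-\chi_1|^2\ge2\operatorname{Re}\langle G,\phi-\chi_1\rangle-\langle\psi,G\rangle.$$
Adding $\langle\chi_1,\mathcal E\chi_1\rangle$ and minimizing gives $g\ge\langle\phi,G\rangle-\langle G,(Q/\mathcal E-K)G\rangle$. The integral of the last term over $k_1,k_2$ is $\lesssim\ell^6\int_{\ell^{-2}}^\infty t^{-3}dt\lesssim\ell^{10}$. ∎

## 4. Bounding Error Terms

Let $\xi$ be a normalized state of fixed particle number and finite kinetic energy. Put
$$n=\Big\langle\sum_kd_k^*d_k\Big\rangle_\xi,\qquad n_1=\Big\langle\sum_{p\notin B_F}\langle p\rangle^2a_p^*a_p\Big\rangle_\xi.$$
Write $d[f]$ for $a[f]$ if $f$ vanishes on $B_F$, and for $a^*[f]$ if $f$ is supported in $B_F$. For vector-valued functions set $|F|^2=L^{-3}\int\|F_x\|^2dx$. Then $|d[f]\xi|\le\|f\|_\infty n^{1/2}$.

Anticommuting two fields at $x$ and $y$ produces a *contraction* $\check h(\pm(x-y))$, where $h$ is the product of their legs. If $\kappa$ is a product of such functions $\check h_0,\check h_1,\dots$, Plancherel's theorem and Young's inequality give
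$$\begin{gathered}L^{-3}\Big|\iint\kappa(x-y)\langle F'_y,F_x\rangle\,dx\,dy\Big|\le\|\hat\kappa\|_\infty|F||F'|,\\ \|\hat\kappa\|_\infty\le\min\Big\{\|h_0\|_\infty\prod_{j\ge1}\|h_j\|_1,\ \|h_0\|_2\|h_1\|_2\prod_{j\ge2}\|h_j\|_1\Big\}.\end{gathered}\tag{4.1}$$
We apply (4.1) after moving all fields at $y$ to the left of those at $x$.

For an antisymmetric symbol $W$, normal ordering in the $d_k$ gives
$$d\Gamma(W)=L^3\langle d\Gamma(W)\rangle_F+\sum_k\Sigma(k)\big(a_k^*a_k-v(k)\big)+\sum_{j=0}^4\mathbb W_j.\tag{4.2}$$
Here $\Sigma(k)=2L^{-3}\sum_{k'\in B_F}W(k,k';k,k')$, and $\mathbb W_j$ is quartic with $j$ factors $d$. The terms $\mathbb W_0$ and $\mathbb W_4$ come from the blocks $QW$ and $QW^*$. If these vanish, we let one field act on $\xi$ on each side and bound the other two in norm. This gives
$$|\langle d\Gamma(W)\rangle_\xi-\langle d\Gamma(W)\rangle_F|\lesssim\|W\|_{\rm lo}\,n.\tag{4.3}$$

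For admissible $\chi$ define
$$T_p=[a_p,d\Gamma(\chi)]\quad(p\notin B_F),\qquad T_k=[a_k^*,d\Gamma(\chi\,vv)]\quad(k\in B_F).$$
Then $\sum_ke(k)d_k^*T_k=d\Gamma(\mathcal E\chi)$.

**Lemma 4.1.** *For admissible $\chi$,*
$$\Big\langle\sum_ke(k)T_k^*T_k\Big\rangle_\xi=\langle d\Gamma(J)\rangle_\xi+\langle d\Gamma(\chi^*\chi e_{12})\rangle_F+O(\ell^4n),\tag{4.4}$$
$$\Big\langle\sum_kT_k^*T_k\Big\rangle_\xi\lesssim\ell^5+\ell^4n,\qquad\Big\langle\sum_{1<|p|\le12}T_p^*T_p\Big\rangle_\xi^{1/2}\lesssim\ell^3+\int\sigma^3d|\lambda|.\tag{4.5}$$

*Proof. Particles.* For one product, $T_p$ is $f^1(p)$ times the Fourier coefficient of $M_x=a^*[f^2]_x\mathsf P_x$, where $\mathsf P_x=a[f^4]_xa[f^3]_x$. Plancherel's theorem and (3.7) give the particle contribution to the first bound in (4.5). For the second bound, restrict $f^2$ to $|p_2|\le16$.

In $\sum_pe(p)T_p^*T_p$, the contraction of the two second legs gives exactly $d\Gamma(J)$. The rest is a superposition of terms
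$$\iint\check h_0(x-y)\,a^*[f^2]_y\,\mathsf P_x'^*\mathsf P_y\,a[\bar f'^2]_x\,dx\,dy.\tag{4.6}$$
Here we use the representation of $\langle p_1\rangle\chi$, so that $h_0$ is bounded. Reorder $\mathsf P_x'^*\mathsf P_y$ and apply (4.1). The expectation of (4.6) is then $\lesssim n\prod_{j=3,4}\|f^j\|_2\|f'^j\|_2$, and the total is $O(\ell^5n)$.

*Holes.* For $k\in B_F$, the operator $T_k$ is a superposition of terms $f^3(k)$ times a Fourier coefficient of $a^*[uf^1]_xa^*[f^2]_xa[vf^4]_x$. This is a product of three fields $d^*$. Normal order $\sum_{B_F}\beta(k)T_k^*T_k$, where $\beta=e$ or $\beta=1$.

The fully contracted terms give the expectation in $\psi_F$. For $\beta=e$ this is the second term in (4.4). For $\beta=1$ it equals the corresponding particle sum, and is $O(\ell^5)$.

Every other term retains a field $d$ on each side. Let leg 1 act on $\xi$ if it is uncontracted, and any remaining leg otherwise. Bound the other uncontracted fields in norm.

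In (4.1), all norms of the outer factor $\beta f^3\bar f'^3v$ are bounded. We take a contraction of legs $1,1'$ in $\|\cdot\|_\infty$, contractions of legs $1,2'$ or $2,1'$ in $\|\cdot\|_2$, and all others in $\|\cdot\|_1$. The first two types never occur together. The result is
$$\lesssim n\,(\|f^2\|_2+\|f^4\|_2)(\|f'^2\|_2+\|f'^4\|_2),$$
which integrates to $O(\ell^4n)$ by (3.7). ∎

**Lemma 4.2.** *Let $\chi=Q\chi$ be admissible and $A=QA$. The difference*
$$\langle[d\Gamma(A)^*,d\Gamma(\chi)]\rangle_\xi-\langle d\Gamma(A^*\chi)\rangle_F$$
*is* (a) $O(\ell^3n+\ell^4\sqrt{nn_1})$ *if $A=Q\mu$ with $\|\mu\|_{\mathcal A(\mathcal Y)}\lesssim\ell^3$, and* (b) $O(\ell^4n)$ *if $A$ is admissible.*

*Proof.* One product contributes $\frac12\int\mathsf Y_x^*\mathsf P_x\,dx$ to $d\Gamma$, where $\mathsf Y_x^*=a^*[uf^1]_xa^*[f^2]_x$. With primes referring to $A$,
$$[\mathsf P_x'^*\mathsf Y'_x,\mathsf Y_y^*\mathsf P_y]=\mathsf P_x'^*[\mathsf Y_x',\mathsf Y_y^*]\mathsf P_y+\mathsf Y_y^*[\mathsf P_x'^*,\mathsf P_y]\mathsf Y_x'.$$

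In the first term, the double contractions give $d\Gamma(A^*\chi)$, to which (3.8) and (4.3) apply. The single contractions have the form (4.6) and contribute $O(\ell^5n)$. In case (a) we use here the representations of $\langle p_1\rangle^{-1}A$ and $\langle p_1\rangle\chi$.

The second term contains at least one contraction, which we take in $\|\cdot\|_\infty$. We have $|\mathsf Y\xi|\le\|f^2\|_2n^{1/2}$, so by (3.7) each admissible symbol contributes a factor $\ell^{5/2}n^{1/2}$. In case (a), $|\mathsf Y'\xi|\le\ell^{-3/2}n_1^{1/2}$, and the total mass is $O(\ell^3)$. ∎

**Lemma 4.3.** *Let $\chi=Q\chi$ be admissible and $T_x=[b_x,d\Gamma(\chi)]$. Then*
$$\Big\|\int h(x)T_x\,dx\Big\|\lesssim\ell^{5/2}\|h\|_{L^2},\qquad\|T_x\|+\ell\|\nabla T_x\|\lesssim\ell^{5/2}.$$
*The contribution of $\chi^{\rm lo}$ to $\|\nabla T_x\|$ is $O(\ell^{5/2})$.*

*Proof.* Let $O=\int hM_x\,dx$, with $M_x$ as in Lemma 4.1. Then $\|O\|^2\le\|\{O^*,O\}\|$, and every term of the normal-ordered anticommutator contains a contraction. Taking one contraction in $\|\cdot\|_\infty$ in (4.1) gives
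$$\|O\|\lesssim\|h\|_{L^2}\max_{2\le i<j\le4}\|f^i\|_2\|f^j\|_2.$$
With (3.7) this proves the first bound. For the pointwise bounds, use $\|M_x\|\lesssim\|f^2\|_2$ on high products. On low products, take $h$ to be a translate of $\check f^1$ or of its gradient. ∎

## 5. Lower Bound

*Proof of Proposition 2.1.* Take $G,\chi,\psi$ from Lemma 3.4, and let $\xi$ have $M\le2N_F$ particles.

**Completing the squares.** Since $(1-\psi)^*V(1-\psi)\ge0$, we have $V\ge G+G^*-\psi^*G$. Define
$$\Theta=\ell^8+\Big\langle\sum_ke(k)(d_k+T_k)^*(d_k+T_k)\Big\rangle_\xi.$$
By (1.7), (3.11) and (4.4),
$$\langle H_M\rangle_\xi\ge\frac{E_F+M-N_F}{L^3}+\Theta-\ell^8+\langle d\Gamma(W)\rangle_\xi-\langle d\Gamma(\chi^*\chi e_{12})\rangle_F-C\ell^4n,\tag{5.1}$$
where
$$W=G'+G'^*-\psi^*G-J=G'+G'^*-\phi^*G+\chi^*G'+\chi^*\chi e_{12}.$$

The operator $W$ is self-adjoint, and $\|W\|_{\rm lo}\lesssim\ell^3$. Since $\phi^*G_0\phi$ is self-adjoint, (3.8) and (3.10) give
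$$\big\|QW-(1-\eta)Qe^{-\mathcal E/\ell^2}G\big\|_{\rm lo}\lesssim\ell^5,\tag{5.2}$$
$$W(k_1,k_2;k_1,k_2)=\langle\phi,G_0\phi\rangle+O(\ell^4)\qquad(|k_1|,|k_2|\le2).\tag{5.3}$$
We insert (4.2) into (5.1). Since $\langle\chi,G'\rangle\ge0$, the constants satisfy
$$\langle d\Gamma(W-\chi^*\chi e_{12})\rangle_F\ge\langle d\Gamma(G)\rangle_F\ge e_{\rm BG}-\ell^8 .$$

**The number of excitations.** Let $\ell^4\le\delta\le1$. Use $d_k^*d_k\le1$ where $e(k)\le\delta$, and $d_k=(d_k+T_k)-T_k$ elsewhere. By (4.5),
$$n\lesssim\delta+\Theta/\delta+\ell^5+\ell^4n.$$
Also $n\lesssim1$. Hence $n\lesssim\Theta^{1/2}$, and in particular $\ell^4n\lesssim\Theta$.

**The quadratic term.** The quantity $\langle\phi,G_0\phi\rangle$ is a radial function of $k_1-k_2$, bounded by $C\ell^3$. Its convolution with the indicator function of the unit ball is radial and has Lipschitz constant $O(\ell^3)$. By (5.3), there is therefore a number $\Sigma_0=O(\ell^3)$ with
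$$|\Sigma(k)-\Sigma_0|\lesssim\ell^3\min\{e(k),1\}+\ell^4.$$
We have $\sum_k(a_k^*a_k-v(k))=M-N_F$. With (4.5), the expectation of the quadratic term is thus bounded by a constant times
$$L^{-3}|M-N_F|+\ell^3(\Theta+\ell^5)+\ell^4\Theta^{1/2}.$$

**The quartic terms.** We claim that legs $f,f'$ of a low product satisfy
$$|d[f']d[f]\xi|\lesssim\ell^{-1}\Theta^{1/2}+\ell^{5/2},\tag{5.4}$$
and that the last term can be omitted if one leg lies outside $B_F$.

Split each leg according to the regions $e\le\ell^4$, $\ell^4<e\le\ell^2$ and $e>\ell^2$. The corresponding fields have norms $O(\ell^2)$, $O(\ell)$ and $O(1)$. If both legs lie in the first region, these norms suffice.

Otherwise let a leg from the outer of the two regions act on $\xi$. By (4.5), $|d[f]\xi|\lesssim\ell^{-2}\Theta^{1/2}+\ell^{5/2}$ in the second region, and $|d[f]\xi|\lesssim\ell^{-1}\Theta^{1/2}+\ell^{5/2}$ in the third. This proves (5.4).

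Now suppose one leg lies outside $B_F$. If it is in the third region, let it act on $\xi$; the second bound in (4.5) then replaces $\ell^{5/2}$ by $\ell^3$. If it is not, the field estimated in norm supplies a factor $\ell$. Since $\ell^3\le\ell^{-1}\Theta^{1/2}$, the claim follows.

Any three factors $d$ in $\mathbb W_j$ include a leg outside $B_F$, and so do any three factors $d^*$. Therefore
$$|\langle\mathbb W_2\rangle_\xi|\lesssim\ell\Theta+\ell^8,\qquad|\langle\mathbb W_1+\mathbb W_3\rangle_\xi|\lesssim\ell^3n^{1/2}\ell^{-1}\Theta^{1/2}\lesssim\ell^2\Theta^{3/4}.$$
For $\mathbb W_0$ and $\mathbb W_4$ we use (5.2). Its explicit term has total mass $O(\ell^3)$, and all its legs satisfy $\|f^j\|_2\lesssim\ell$. Estimating the two hole legs in norm gives
$$|\langle\mathbb W_0+\mathbb W_4\rangle_\xi|\lesssim\ell^5\cdot\ell^{-1}\Theta^{1/2}.$$

Finally, $\Theta-C(\ell\Theta+\ell^2\Theta^{3/4}+\ell^4\Theta^{1/2})\ge-C'\ell^8$ by Young's inequality, and $E_F/L^3\to\frac35\rho$. ∎

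## 6. Upper Bound

### 6.1. Softening the core

Write $B_r$ for the ball of radius $r$ about the origin in position space.

**Lemma 6.1.** *There is a unitary $U$ on the odd functions in $L^2(B_{5\ell/2})$ which, extended by the identity, satisfies*
$$\|\nabla h\|_2^2\lesssim\|\nabla Uh\|_2^2+\int_{B_\ell}V|Uh|^2\lesssim\|\nabla h\|_2^2$$
*for odd $h\in H_0^1(B_{3\ell})$, and maps this space onto itself. If $V\le\ell^{-2}$ one may take $U=1$.*

*Proof.* Scale to $\ell=1$, and regard $H(r)=rh(r\,\cdot)$ as a function with values in $L^2(S^2)$. For $0<s<\frac12$, rotate the pair $(H(2-s),H(2+s))$ by the angle $\frac\pi4(1-2s)$. This defines a parity-preserving unitary $\mathcal F$.

The new inner trace at $r=2$ is $(H(2^-)-H(2^+))/\sqrt2$. Hence $\mathcal F$ is an isomorphism from $H^1(\mathbb R^3)$ onto $H_0^1(B_2)\oplus H^1(B_2^c)$.

Let $U_0$ map the $j$-th odd Dirichlet eigenfunction of $-\Delta$ on $B_2$ to that of $-\Delta+V1_{B_1}$. The annulus $B_2\setminus B_1$ contains two antipodal balls of radius $\frac12$. By the min-max principle, the ratio of the corresponding eigenvalues lies in $[1,16]$. Take $U=\mathcal F^{-1}(U_0\oplus1)\mathcal F$. ∎

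**Definition 6.2.** A Hermitian form $\tilde V$ on odd functions and a family $\tilde\chi$ are a *soft pair* if the following hold.

(S1) $\tilde V[h]=\tilde V_{\rm in}[h]+\int_{|x|>3\ell}V|h|^2$, where $|\tilde V_{\rm in}[h]|\lesssim\int_{B_{3\ell}}(|\nabla h|^2+\ell^{-2}|h|^2)$.

(S2) $\tilde\chi=Q\tilde\chi$ is admissible, and $\tilde\psi=\phi\,vv-\tilde\chi$ satisfies $\|\tilde\psi\|_{\mathcal X}\lesssim1$.

(S3) $\tilde\chi^{\rm hi}=q\cdot\mathbf g(p_2)\,vv+\int f^2f^3f^4d\lambda$, where $\mathbf g$ and $f^2$ vanish on $B_F$ and
$$\|\mathbf g\|_2+\ell\|\langle p\rangle\mathbf g\|_2+\int\|\langle p\rangle f^2\|_2\,d|\lambda|\lesssim\ell^{5/2}.$$

The *energy* of the pair is $\tilde e=L^{-6}\sum_{k_1,k_2\in B_F}\big(\langle\tilde\chi,\mathcal E\tilde\chi\rangle+\tilde V[\tilde\psi]\big)$.

**Lemma 6.3.** *Take $\chi,\psi$ from Lemma 3.4, and put $\omega=(1-U^{-1})\psi$. Then*
$$\tilde V[h]=2\|\nabla Uh\|_2^2+\int V|Uh|^2-2\|\nabla h\|_2^2,\qquad\tilde\chi=Q(\chi+\omega)$$
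*form a soft pair with $\tilde e\le e_{\rm BG}+C\ell^8$.*

*Proof.* Lemma 6.1 applied to $\theta h$, together with (3.3), gives (S1).

With $h=\phi-K_1G$ we have $G=G_0h$ and $\psi=h-K_0G_0h$. Thus $\omega$ is a fixed linear function of $h$. Since $\int_{B_\ell}V|\psi|^2\le\langle\theta\psi,G_0h\rangle$, Lemma 6.1 and Hardy's inequality give
$$\|\omega\|_{H^1}\lesssim\|\theta h\|_{H^1}+\|G_0h\|_{H^{-1}}.\tag{6.1}$$

Write $h=iq\cdot x\,\zeta_0+h'$. We claim that
$$\|\theta h'\|_{\mathcal A(H^1)}+\|G_0h'\|_{\mathcal A(\mathcal Y_1)}\lesssim\ell^3.$$
For the parts $(1-\zeta_0)\phi$ and $K_1G$ of $h'$, this follows from Lemma 3.3 and (3.10). The remaining part is a superposition of functions $h_3$ supported in $C_0$ with $|h_3|+|x||\nabla h_3|\lesssim|x|^3$. For these, $\|\theta h_3\|_{H^1}\lesssim\ell^{7/2}$, and (3.2) gives $\|V(1-\theta)h_3\|_{H^{-1}}\lesssim\ell^3$. Hence $\|G_0h_3\|_{H^{-1}}\lesssim\ell^3$, and Lemma 3.3 completes the claim.

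It follows that each of $G$ and $(1-\Delta)\omega$ has the form $q\cdot\boldsymbol\mu+\mu'$. Here $\boldsymbol\mu$ is a fixed vector of core distributions, and $\|\mu'\|_{\mathcal A(\mathcal Y_1)}\lesssim\ell^3$.

We also obtain $\|\omega\|_{\mathcal A(H^1)}\lesssim\ell^{3/2}$. As $\omega$ is odd and supported in $B_{3\ell}$, this implies $\|\omega\|_{\mathcal A(\mathcal Y)}\lesssim\ell^5$. By Lemma 3.1, the family $\omega^<=(1-uu)\,vv\,\omega$ satisfies $\|\omega^<\|_{\mathcal X}\lesssim\ell^5$.

Put $\tilde\chi^{\rm hi}=vv(\chi^{\rm hi}+\eta\hat\omega)$. Then $\tilde\chi$ is admissible by Lemma 3.1(a). The formula $\tilde\psi=vv(h-K_0G-\omega)+\omega^<$ completes the proof of (S2).

For (S3), note that $\tilde\chi^{\rm hi}$ is a sum of two terms $vv\,m\,(q\cdot\hat{\boldsymbol\mu}+\hat\mu')$. In each, $m=O(\langle p\rangle^{-2})$ and its derivatives are $O(\langle p\rangle^{-3})$. Lemma 3.1(a) handles $\mu'$.

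Regard $m\hat{\boldsymbol\mu}$ as a function of $(k_1,k_2)$ with values in the norm $\|\langle p_2\rangle\,\cdot\,\|_2$. By (3.5) and (3.6), all its derivatives of positive order are $O(\ell^{5/2})$. So (S3) holds, with $\mathbf g$ the sum of the two values at $k_1=k_2=0$.

It remains to estimate $\tilde e$. The operator $D=-2\Delta-2|q|^2$ annihilates $\phi$, and $\phi-\chi-\omega=U^{-1}\psi$. By unitarity,
$$\langle\chi+\omega,D(\chi+\omega)\rangle+\tilde V[U^{-1}\psi]=\langle\chi,\mathcal E\chi\rangle+\langle\psi,V\psi\rangle.$$
Removing $\omega^<$ changes the kinetic term by $O(\ell^{10})$, since the Fourier supports of $\omega^<$ and $\tilde\chi$ are disjoint. It changes the $\tilde V$ term by $O(\ell^3\|\omega^<\|_{\mathcal X})=O(\ell^8)$. Now use (3.12) and Lemma 3.5. ∎

### 6.2. The trial state for a soft pair

For a soft pair put
$$S=d\Gamma(\tilde\chi),\qquad B=S^*-S,\qquad\xi_t=e^{tB}\psi_F,\qquad\xi=\xi_1.$$
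These states are translation invariant and have $N_F$ particles. The letter $\mathsf D$ stands for either $1$ or $\ell$ times a first derivative in one position variable.

For a fixed number $A$, let $w$ be the periodization of
$$\ell^{-2}1_{|x|\le A\ell}+\ell^{-1}\int_{|s-|x||\le A\ell}(V_>+V_\infty)(s)\,ds.$$
The value $A=50$ will suffice. Put $r_\ell(x)=\min\{1,|x|+\ell\}$. By (1.3),
$$\|w\|_\infty\lesssim\ell^{-2},\qquad\int wr_\ell^2\lesssim\ell^3,\qquad\|w\|_1\lesssim\ell,\qquad\|w\|_{3/2}\lesssim1.\tag{6.2}$$
The part $w_\infty$ coming from $V_\infty$ satisfies $\|w_\infty\|_1+\|w_\infty\|_\infty\lesssim\ell^8$.

**Lemma 6.4.** *For a soft pair, $\langle\mathbb K+d\Gamma(\tilde V+V_\infty)\rangle_\xi\le L^{-3}E_F+\tilde e+C\ell^8$. Moreover,*
$$\mathcal R:=L^{-3}\sum_{\mathsf D}\iiint_{|x-y|\le A\ell}w(x-z)\,\|\mathsf Da_za_ya_x\xi\|^2\lesssim\ell^8 .$$

*Proof.* We repeatedly use the Duhamel bound
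$$O_0\psi_F=0\quad\Longrightarrow\quad\|O_s\xi_s\|\le\int_0^s\|(\partial_tO_t+[O_t,B])\xi_t\|\,dt.\tag{6.3}$$

**One field.** We have $[d_k,B]=-T_k$ and $[b_x,B]=-T_x$. Lemma 4.3 gives $\|\mathsf Db_x\xi_t\|\lesssim\ell^{5/2}$. There are equally many particles and holes, so $n\lesssim\ell^5$ and $n_1\lesssim\ell^3$ in every $\xi_t$.

By (6.3), Jensen's inequality, (4.4), (4.3) and (3.8),
$$\langle\mathbb K\rangle_\xi-L^{-3}E_F\le\int_0^1\Big\langle\sum_ke(k)T_k^*T_k\Big\rangle_{\xi_t}dt\le L^{-6}\sum_{k_1,k_2}\langle\tilde\chi,\mathcal E\tilde\chi\rangle+C\ell^8.\tag{6.4}$$

Let $c,c'$ be fields $a[f]_x$ with $|f|\le v$. The commutator $[c,B]$ is a superposition of bounded Fourier multipliers applied to $a^*[\bar f^4]_x\mathsf Y_x$. Translation invariance, Plancherel's theorem and (3.7) give $\|[c,B]\xi_t\|\lesssim\ell^{5/2}n^{1/2}$. Moreover
$$[cc',B]=c[c',B]-c'[c,B]+\{[c,B],c'\}.$$
The last term is a superposition of the $\mathsf Y_y$, integrated against a product of two contractions. That product has $L^1$ norm at most $\|f^3\|_2\|f^4\|_2$. Hence
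$$\|[c,B]\xi_t\|+\|[cc',B]\xi_t\|\lesssim\ell^5.\tag{6.5}$$

Lemma 4.3 also gives $\|[a^*[f^2]_x,B]\|\lesssim\ell^{5/2}\|f^2\|_2$. Using (6.5), Plancherel's theorem and (3.7), we find $\|[\mathsf DT_x,B]\xi_t\|\lesssim\ell^5$. So (6.3) with $O_t=\mathsf D(b_x+tT_x)$ yields
$$\|\mathsf D(b_x+T_x)\xi\|\lesssim\ell^5.\tag{6.6}$$

**Two fields.** By (S3) and Lemma 4.3,
$$T_x=\text{const}\cdot a^*[\mathbf g]_x\cdot c_x\nabla c_x+T_x',\qquad\|T'_x\|+\|\nabla T'_x\|\lesssim\ell^{5/2}.$$
Since $c_x^2=0$, we have $\|c_yc_x\|\lesssim\min\{1,|x-y|\}$. The operator $c_yT_x'-c_xT_y'$ vanishes for $x=y$ and has gradient $O(\ell^{5/2})$. Together with (6.6), this shows
$$\|\mathsf D(c_yb_x+b_yc_x)\xi\|\lesssim\ell^{5/2}r_\ell(x-y).\tag{6.7}$$

In terms of (S3), define
$$\gamma=|\check{\mathbf g}|+\ell|\nabla\check{\mathbf g}|,\qquad\gamma'=\ell^{5/2}+\int\big(|\check f^2|+\ell|\nabla\check f^2|\big)d|\lambda|.$$
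Add their reflections to make them even, and put $\bar\gamma=\gamma+\gamma'$. By (6.2) and Sobolev's inequality,
$$\|\gamma\|_{L^2}^2\lesssim\ell^5,\qquad\int w\gamma'^2\lesssim\ell^5,\qquad\int w\bar\gamma^2\lesssim\ell^3.\tag{6.8}$$
The same bounds hold for translates of $w$.

Let $Z_{xy}=\{b_y,T_x\}=-Z_{yx}$. This is a superposition of products $cc'$; a low product contributes mass at most $\|f^1\|_2\|f^2\|_2$. Therefore $\|\mathsf DZ_{xy}\|\lesssim\bar\gamma(x-y)$, and
$$\|\mathsf Dc_zZ_{xy}\|\lesssim\gamma(x-y)\,r_\ell(x-z)+\gamma'(x-y).\tag{6.9}$$

We have $[b_yb_x,B]=-Z_{xy}+T_xb_y-T_yb_x$. Similarly, $[b_zb_yb_x,B]$ is a sum of terms $Zb$ and $Tbb$. By (6.3), (6.5) and Lemma 4.3,
$$\begin{gathered}\|\mathsf D(b_yb_x+tZ_{xy})\xi_t\|\lesssim\ell^{5/2}\bar\gamma(x-y),\\ \|\mathsf Db_zb_yb_x\xi\|\lesssim\ell^{5/2}\big(\bar\gamma(x-y)+\bar\gamma(x-z)+\bar\gamma(y-z)\big).\end{gathered}\tag{6.10}$$
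In particular $\|\mathsf Da_ya_x\xi\|\lesssim1+\bar\gamma(x-y)$. With (3.1) this gives $\langle d\Gamma(V_\infty)\rangle_\xi\lesssim\ell^8$.

**The interaction.** Put $\tilde G=\tilde V\tilde\psi$. By (S1), (S2), (3.4) and (3.6), $\|\tilde G\|_{\mathcal A(\mathcal Y)}\lesssim\ell^3$. Write
$$\tilde V=\tilde G+\tilde G^*-\tilde\psi^*\tilde G+(1-\tilde\psi)^*\tilde V(1-\tilde\psi).$$
The expectation of the last term is obtained by applying the form $\tilde V$, in the variable $x-y$, to
$$(c_yb_x+b_yc_x+b_yb_x+Z_{xy})\xi.$$
By (3.1), (6.7) and (6.10), it is $\lesssim\ell^5\int w(r_\ell^2+\bar\gamma^2)\lesssim\ell^8$.

The symbols $(1-Q)\tilde G$ and $\tilde\psi^*\tilde G$ are covered by (4.3), with error $O(\ell^8)$. For $Q\tilde G$, Lemma 4.2(a) gives
$$\langle d\Gamma(Q\tilde G)^*\rangle_\xi=-\int_0^1\langle[d\Gamma(Q\tilde G)^*,S]\rangle_{\xi_t}dt=-\langle d\Gamma(\tilde G^*\tilde\chi)\rangle_F+O(\ell^8).$$
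Adding these terms yields $\langle d\Gamma(\tilde V)\rangle_\xi=\langle d\Gamma(\tilde\psi^*\tilde G)\rangle_F+O(\ell^8)$. With (6.4), this proves the energy bound.

**Three fields.** Let $|x-y|\le A\ell$, and expand each $a=b+c$. The terms with at least two factors $c$ are $O(\ell\,r_\ell(x-z))$. Here we use $c_zc_yc_x=(c_z-c_x)(c_y-c_x)c_x$ and $\|\mathsf Db\xi\|\lesssim\ell^{5/2}$. For the other terms use (6.9) and (6.10). Altogether,
$$\|\mathsf Da_za_ya_x\xi\|\lesssim\big(\ell+\gamma(x-y)\big)r_\ell(x-z)+\gamma'(x-y)+\sum_{x'\in\{x,y\}}(\ell\gamma+\gamma')(x'-z).$$
By (6.2) and (6.8), the three terms contribute $O(\ell^5\cdot\ell^3)$, $O(\ell^7\cdot\ell)$ and $O(\ell^3\cdot\ell^5)$ to $\mathcal R$. ∎

### 6.3. Restoring the core

*Proof of Proposition 2.2.* Take the soft pair of Lemma 6.3, and regard $\xi$ as a function of $x_1,\dots,x_{N_F}$.

**Deleting clusters.** Let $t_i$ be the distance from $x_i$ to its second nearest neighbour. Put $\vartheta_i=\vartheta(t_i)$, where $\vartheta$ equals $\pi/2$ on $[0,30\ell]$, vanishes on $[31\ell,\infty)$ and is linear in between. For a set $I$ of indices define
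$$F_I=\prod_{i\in I}\cos\vartheta_i\prod_{i\notin I}\sin\vartheta_i,\qquad\Phi_I=F_I\xi,\qquad\pi_M=\sum_{|I|=M}\|\Phi_I\|^2.$$
Then $\sum_IF_I^2=1$, and almost everywhere
$$\sum_I|\nabla_j\Phi_I|^2=|\nabla_j\xi|^2+\sum_i|\nabla_j\vartheta_i|^2|\xi|^2\le|\nabla_j\xi|^2+C\ell^{-2}|\xi|^2.\tag{6.11}$$
The inequality holds because $x_j$ is the second nearest neighbour of at most two points in each narrow cone with apex $x_j$.

The expected number of indices with $t_i\le31\ell$ is at most $\ell^2\mathcal RL^3$. This proves the bound on $\sum\pi_M(N_F-M)$. It also shows that the localization term in (6.11), summed over $j$ and integrated, is $O(\mathcal RL^3)$.

**Transforming close pairs.** The function $\Phi_I$ is antisymmetric in $(x_i)_{i\in I}$, and we treat the other variables as parameters. On its support, pairs in $I$ at distance less than $3\ell$ are disjoint. The centre of each such pair is more than $25\ell$ away from all other particles and centres.

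For a partial matching $\mathfrak m$ of $I$, let $\Omega_{\mathfrak m}$ be the set of configurations in which

- matched particles are less than $3\ell$ apart;
- unmatched particles are at least $3\ell$ apart from each other;
- the centre of each matched pair is more than $10\ell$ away from all other such centres and all unmatched particles.

These sets are disjoint and cover the support of $\Phi_I$. Each is a product of balls in the relative coordinates of the matched pairs. On $\Omega_{\mathfrak m}$, apply $U$ in each of these coordinates. Call the result $\Psi_I$.

The function $\Psi_I$ is antisymmetric, and $\|\Psi_I\|=\|\Phi_I\|$. It lies in $H^1$: it vanishes near the $10\ell$ boundaries, and the definitions agree across the $3\ell$ boundaries, where $U$ is the identity. Its energy in the variables $I$ is thus at least $E_{|I|}\|\Phi_I\|^2$. We bound this energy from above in three parts.

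1. The kinetic energy plus the $V$-interaction within matched pairs equals the kinetic energy plus the $\tilde V_{\rm in}$-interaction of $\Phi_I$. The interaction between unmatched particles is unchanged.

2. For the interaction of a matched particle with a particle other than its partner, apply (3.1) with $\lambda=\ell$ in the centre of mass of the pair. This derivative commutes with all the unitaries. After enlarging the weight so that it depends only on centres and unmatched positions, we can remove the unitaries. By (6.11), the sum over $I$ is $O(\mathcal RL^3)$.

3. Periodic images of $V_\infty$ may act within a matched pair. Use (3.1), Lemma 6.1, $\|w_\infty\|_\infty\lesssim\ell^8$ and $\|\mathsf Da_ya_x\xi\|\lesssim1+\bar\gamma$. The total contribution is $O(\ell^8L^3)$.

It remains to compare $\sum_{I\ni i,j}\tilde V_{\rm in}[\Phi_I]$ with $\tilde V_{\rm in}[\xi]$, both taken in the variable $x_i-x_j$. Fix the centre of this pair and all other positions.

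If no third particle lies within $40\ell$ of the centre, the two expressions are equal. Indeed, for $|x_i-x_j|<3\ell$ the function $F_I$ is then independent of $x_i-x_j$, and it vanishes unless $i,j\in I$. Otherwise we bound both expressions by (S1) and (6.11), at a total cost $O(\mathcal RL^3)$.

The interaction at distances beyond $3\ell$ is a nonnegative multiplication operator, so deleting particles lowers it. We conclude that
$$L^{-3}\sum\pi_ME_M\le\langle\mathbb K+d\Gamma(\tilde V+V_\infty)\rangle_\xi+C\mathcal R+C\ell^8.$$
Lemmas 6.3 and 6.4 finish the proof. ∎

## 7. Finalizing the Proofs

### 7.1. Explicit formulas

*Proof of Corollary 1.6.* Let $V$ first be bounded and compactly supported, and put $h=\sin(q\cdot x)$. By Lemma 3.5 and (3.10),
$$e_{\rm BG}=(2\pi)^{-6}\iint\langle h,G_0h\rangle\,dk_1dk_2+O(\ell^5).$$
The identity $G_0=V(1-K_0G_0)$ gives
$$\int\nu h^2-\langle h,G_0h\rangle=\langle y,G_0h\rangle,\qquad y=K_0(\nu h)-\varphi_0h.$$
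By the scattering equation,
$$(1-2\Delta)y=-(1+2|q|^2)\varphi_0h+4\varphi_0'\,(\partial_rh-h/r).$$

From (1.5) and $\varphi_0\le1$ we get $\int_0^r\nu t^4dt\le6r^3$ and $r|\varphi_0'|\le3\varphi_0$. With (1.3), we also get $\varphi_0\lesssim\ell^3(1+r^{-3})$. The right-hand side above is therefore $O(\min\{r,\ell^3r^{-2}\}+\ell^3)$.

Convolution with the kernel of $K_0$ gives $\|y\|_{C^1}\lesssim\ell^2$. So $|\langle y,G_0h\rangle|\lesssim\ell^5$ by (3.3) and (3.9). Since the average of $h^2$ over $k_1,k_2$ is $\frac12(1-\mathfrak j^2)$,
$$e_{\rm BG}=\frac{\rho^2}2\int(1-\mathfrak j^2)\,d\nu+O(\ell^5).$$
This passes to the limit $V_j\uparrow V$, because $\nu_j\le V$ at infinity and $\int_0^r\nu_jt^4dt\le6r^3$. Theorem 1.2 now gives (1.6).

For the second formula use $\ell=5a$, $a\le R$ and $1-\mathfrak j(t)^2=t^2/5+O(t^4)$. ∎

*Proof of Corollary 1.7.* Restore $k_F$. In the three cases, (1.3) holds with $\ell^3$ of order $k_F^{s-5}$, $|\log k_F|$ and $1$. The error in (1.6) is therefore within the stated one.

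For $s\le5$, rescale the integral in (1.6) and use $\varphi_0\to0$ at infinity. For $5<s<7$, first subtract $t^2/5$ from $1-\mathfrak j(t)^2$. Since $\varphi_0\le a^3/r^3$, the measure $\nu-\lambda|x|^{-s}dx$ has a finite fourth absolute moment and contributes $O(k_F^7)$.

For $s\ne5$ we find that $3\pi c_s$ is the analytic continuation of
$$-\int_0^\infty t^{2-s}\,\mathfrak j(t)^2dt=-\frac{9\pi}2\int_0^\infty t^{-s-1}J_{3/2}(t)^2dt.$$
For $-1<s<3$, the last integral is the Weber–Schafheitlin integral
$$\frac{\Gamma(s+1)\Gamma(\frac{3-s}2)}{2^{s+1}\Gamma(1+\frac s2)^2\Gamma(\frac{5+s}2)}.\qquad∎$$

### 7.2. Optimality

The idea is to test the gas with a weak, slowly varying potential. In (1.4), such a potential charges an extra energy for the norm of $\chi$. In the many-body state this charge is absent, because exciting a close pair hardly changes the density at long wavelengths.

*Proof of Proposition 1.3.* Fix $0<\delta<1$ and $\tau>0$. Let $V_1\ge0$ be a radial Schwartz function with $V_1(0)=1$, such that $\hat V_1\ge0$ is supported in $|k|\le\delta$. Put
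$$V_0=\ell^{-2}1_{|x|\le\ell},\qquad V=V_0+\tau\ell^3V_1.$$
Then $V$ satisfies (1.3) with $\ell$ replaced by $C_{\delta,\tau}\ell$. Below, $o(\cdot)$ refers to $L\to\infty$ followed by $\ell\to0$, at fixed $\delta,\tau$.

Let $\chi,G,G',G_0$ belong to $V_0$, and set
$$\tilde\chi=Q\chi+\chi_1,\qquad\chi_1=\tau\ell^3\,Q\int_0^{\ell^{-3/2}}e^{-t\mathcal E}dt\ \widehat{V_1\phi}.$$
By Lemma 6.3 with $U=1$, the pair $(V_0,Q\chi)$ is soft. The symbol $\chi_1$ consists of low products with $\sigma\lesssim(1+t)^{-1/2}$. Hence, for small $\ell$, the pair $(V_0,\tilde\chi)$ is soft with universal constants, and Lemma 6.4 applies to its state $\xi$.

**Step 1: $\tilde\chi$ almost minimizes (1.4) for $V$.** We pass to $\mathbb R^3$ by Riemann sums, as in Lemma 3.5. The excess over the minimum is $\langle r,\mathcal E^{-1}r\rangle$, where
$$r=Q(V\tilde\psi)-\mathcal E\tilde\chi=Q\big(G'+\tau\ell^3e^{-\mathcal E/\ell^{3/2}}V_1\phi-V_0\chi_1-\tau\ell^3V_1\tilde\chi\big).$$
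As in Lemma 3.5, the first two terms contribute $O_{\delta,\tau}(\ell^9)$ after integration over $k_1,k_2$. The last two have $H^{-1}$ norm $O_{\delta,\tau}(\ell^{9/2}|\log\ell|)$. Moreover $\mathcal E\gtrsim e_{12}\langle p\rangle^2$, and $1/e_{12}$ is integrable. The total excess is thus $o(\ell^8)$.

**Step 2: the term $\int V_1|\tilde\chi|^2$.** Testing with $\theta\phi$ gives
$$\langle V_0\phi,K_0G_0\phi\rangle=\langle V_0\phi,(K_0^{-1}+V_0)^{-1}V_0\phi\rangle\gtrsim|q|^2\ell^3.$$
Hence $\|K_0G_0\phi\|_{L^2(B_\ell)}\gtrsim|q|\ell^{5/2}$. By (3.10), $\tilde\chi-K_0G_0\phi$ is $o(\ell^{5/2})$ in this norm. So, with a universal $c_1>0$,
$$L^{-6}\sum_{k_1,k_2\in B_F}\int V_1|\tilde\chi|^2\ge c_1\ell^5.\tag{7.1}$$

**Step 3: the many-body expectation of $V_1$.** Split $\varrho_k=\int e^{ikx}a_x^*a_x\,dx$ into $\varrho_k^0+\varrho_k^++\varrho_k^-$. These parts correspond to $b_x^*b_x+c_x^*c_x$, to $b_x^*c_x$ and to $c_x^*b_x$. Write $\sum'=\frac12L^{-6}\sum_{k\ne0}\hat V_1(k)$. Up to a constant depending only on the particle number, $\langle d\Gamma(V_1)\rangle_\xi=\sum'\|\varrho_k\xi\|^2$.

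We have $[\varrho_{-k}^-,\varrho_k^+]\le\|\varrho_k^+\psi_F\|^2$, and momentum conservation gives $[\varrho_{-k}^-,\varrho_k^0]=0$. The Cauchy–Schwarz inequality then yields
$$\langle d\Gamma(V_1)\rangle_\xi\le\langle d\Gamma(V_1)\rangle_F+2\operatorname{Re}\langle d\Gamma(QV_1\phi)\rangle_\xi+C{\sum}'\big(\|\varrho_k^0\xi\|^2+\|\varrho_k^-\xi\|^2\big).$$

The symbol $\ell^{5/2}QV_1\phi$ is admissible up to a factor depending on $\delta$. By Lemma 4.2(b), the second term is $-2\operatorname{Re}\langle d\Gamma(\tilde\chi^*V_1\phi)\rangle_F+o(\ell^5)$.

Only particle momenta $|p|\le2$ occur in $\varrho_k^-$. So (4.5), (6.3) and Plancherel's theorem give $\sum'\|\varrho_k^-\xi\|^2=O_{\delta,\tau}(\ell^6)$.

Since $\varrho_k^0\psi_F=0$, we can apply (6.3) to $\varrho_k^0$. Put $S_k=[\varrho_k^0,S]$, so that $[\varrho_k^0,B]=-S_k-S_{-k}^*$. We have
$$[b_x^*b_x+c_x^*c_x,S^*]=-T_x^*b_x+c_x^*[c_x,B].$$
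By Lemma 4.3 and (6.5), this is $O(\ell^5)$ on $\xi_t$. Hence $\sum'\|S_k^*\xi_t\|^2=O_\delta(\ell^{10})$.

The operator $S_k$ arises from $S$ by shifting one leg of each product by $k$, restricting it by $u$ or $v$, and inserting $e^{ikx}$. This phase does not change $\|\hat\kappa\|_\infty$ in (4.1). The proof of Lemma 4.2(b) therefore gives
$$\|S_k\xi_t\|^2=\|S_k^*\xi_t\|^2+\|S_k\psi_F\|^2+O(\ell^9L^3).$$

Up to a Hilbert–Schmidt error $O_{\delta,\tau}(\ell^3L^{3/2})$, the symbol $\tilde\chi$ equals $vv$ times the smooth function $\eta\,\widehat{G_0\phi}/(2|p|^2-2|q|^2)$. By (3.5), this function and its first derivatives have norm $O(\ell^{5/2})$ in $L^2(dp)$. A shift by $|k|\le\delta$ changes $v$ by $O(\delta^{1/2})$ in $\|\cdot\|_2$. Thus $\|S_k\psi_F\|^2\le(C\delta+o(1))\ell^5L^3$.

Since $\sum'1\to\frac12$, these bounds and (7.1) give
$$\langle d\Gamma(V_1)\rangle_\xi\le L^{-6}\sum_{k_1,k_2\in B_F}\int V_1|\tilde\psi|^2-\big(c_1-C\delta-o(1)\big)\ell^5 .$$

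**Conclusion.** Combining this with Lemma 6.4 and Step 1,
$$L^{-3}E_{N_F}\le\tfrac35\rho+e_{\rm BG}[V]+\big(C-\tau(c_1-C\delta)+o(1)\big)\ell^8,$$
with $C$ universal. Choose first $\delta$ small and then $\tau$ large. ∎
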